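\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\N}{\mathbb N}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\ga}{\gamma}
\newcommand{\si}{\sigma}
\newcommand{\ka}{\kappa}
\newcommand{\ze}{\zeta}
\newcommand{\lea}{\lessapprox}
\newcommand{\LR}[1]{\langle #1\rangle}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
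\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\ti}{\widetilde}
\newcommand{\ha}{\widehat}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\supp}{\operatorname{supp}}

\title[Almost global existence for Klein--Gordon equations]
{Cancellation properties and almost global existence for one dimensional quasilinear Klein--Gordon equations with non-localized data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Klein--Gordon equation, Euler--Poisson system, normal form, lifespan, bilinear estimate}

\begin{document}

\begin{abstract}
We show that solutions of size $\e$ to quasilinear Hamiltonian Klein--Gordon equations on $\R$ exist for a time $\e^{-K}$, for every $K$, when the data are small in a sufficiently high Sobolev space. No spatial weight, null condition or sign condition is assumed. On a circle of length $2\pi\ell$ with $1\le\ell\le\e^{-K}$ we obtain the lifespan $\ell\e^{-2+}$. The results apply to the Euler--Poisson system for electrons. The proof combines the normal form reduction with a cancellation of the resonant parts, which is made effective by a change of the frequency variable depending on the solution.
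\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the lifespan of small solutions to
\begin{align}
&\p_t^2u-\p_x^2u+u=\cN(u):=\p_x\big(F_2(u,\p_xu)\big)-F_1(u,\p_xu),\label{KG}\\
&(u,\p_tu)(0)=\varphi\in\cH^s:=H^{s+1}\times H^s,\label{data}
\end{align}
where $u$ is real valued and $x\in\R$ or $x\in\T_\ell:=\R/2\pi\ell\Z$. The function $F\in C^\infty(\R^2;\R)$ satisfies $F(y)=O(|y|^3)$ at the origin, and subscripts denote its partial derivatives. The equation is Hamiltonian, with energy density
\begin{equation}\label{dens}
\mathfrak e:=\tfrac12\big((\p_tu)^2+(\p_xu)^2+u^2\big)+F(u,\p_xu).
\end{equation}

Long lifespans for data of size $\e$ are known in two situations. The first is that of spatially localized data on $\R$, where one can combine Shatah's normal form \cite{Sh} with the $t^{-1/2}$ decay. Moriyama, Tonegawa and Tsutsumi \cite{MTT} obtained the lifespan $\exp(c\e^{-2})$ for semilinear equations, and Delort \cite{D01} proved global existence for quasilinear equations under a null condition. The second is that of a fixed circle and a generic mass parameter, where Birkhoff normal forms give the lifespan $\e^{-K}$ for every $K$. This property, called almost global existence, is due to Bambusi \cite{Ba} in the semilinear case and to Delort \cite{D12} in the quasilinear Hamiltonian case.

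For data which are only small in $\cH^s(\R)$, there is no uniform decay and the resonances cannot be removed by a parameter. Delort \cite{D97} obtained the lifespan $\e^{-4}$, up to logarithms, for a class of semilinear equations, and Huang, Ifrim and Tataru \cite{HIT} obtained $\e^{-4}$ for quasilinear ones. We know of no longer lifespan in the literature for the class \eqref{KG}. More is known for cubic equations with phase rotation symmetry. In the defocusing case, Ifrim and Tataru proved global existence for Schr\"odinger flows \cite{IT1,IT3} and for semilinear flows with general dispersion relations \cite{IT4}; see also \cite{IMT}. In the focusing case, where small solitons may exist, they reached the time $\e^{-8}$ for Schr\"odinger flows \cite{IT2,IT3}. We show that for \eqref{KG} the lifespan exceeds every power of $1/\e$.

\begin{thm}\label{thm_R}
Let $K\in\N$. For every sufficiently large integer $s\ge s_0(K)$ there exist $\e_0,C>0$ with the following property. If $\|\varphi\|_{\cH^s(\R)}\le\e\le\e_0$ and $T=\e^{-K}$, then \eqref{KG}--\eqref{data} has a unique solution with $(u,\p_tu)\in C([-T,T];\cH^s)$, and
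\begin{equation}\label{bound}
\sup_{|t|\le T}\|(u,\p_tu)(t)\|_{\cH^s}\le C\e.
\end{equation}
\end{thm}

We deduce it from a periodic result which is uniform in the period.

\begin{thm}\label{thm_T}
Let $K\in\N$ and $0<\theta<1$. For every integer $s\ge s_0(K,\theta)$ there exist $\e_0,C>0$ such that the same conclusion holds on $\T_\ell$ with $T=\ell\e^{-2+\theta}$, whenever $\|\varphi\|_{\cH^s(\T_\ell)}\le\e\le\e_0$ and $1\le\ell\le\e^{-K}$.
\end{thm}

\begin{rem}
The solutions in Theorem \ref{thm_R} need not disperse. The class \eqref{KG} contains the sine-Gordon equation, which has breathers of arbitrarily small $\cH^s$ norm. In Theorem \ref{thm_T}, $\ell\e^{-2}$ is the cubic time scale of a wave spread evenly over $\T_\ell$; the theorem nearly reaches it for all data, however concentrated. Our $s_0$ grows with $K$, and we make no claim about global existence.
\end{rem}

An example is the Euler--Poisson system for an electron fluid,
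\begin{equation}\label{EP}
\p_tE=nv,\qquad \p_tv+v\p_Xv+n^{-1}\p_XP(n)=-E,\qquad n=1-\p_XE,
\end{equation}
with a smooth pressure law normalized by $P'(1)=1$. Guo, Han and Zhang \cite{GHZ} proved the absence of shocks for small localized data and a cubic pressure law. In the Lagrangian coordinate $x=X-E(t,X)$, the function $u(t,x)=E(t,X)$ satisfies $\p_tu=v$ and solves \eqref{KG} with $F=F(\p_xu)$ and $F'(y)=P(1)-P((1+y)^{-1})-y$. For small solutions this change of variables preserves the $\cH^s$ norm up to a constant. Hence we have the following.

\begin{cor}
Let $K$ and $s$ be as in Theorem \ref{thm_R}. If $\|(E,v)(0)\|_{\cH^s(\R)}\le\e$ and $\e$ is small, then the solution of \eqref{EP} exists and is $O(\e)$ in $\cH^s$ for $|t|\le\e^{-K}$.
\end{cor}

Our strategy has a parallel in the work of Kato and Tsugawa \cite{KT1,KT2} on fifth order KdV and modified KdV type equations. They remove the non-resonant parts by repeated normal form reductions. The resonant parts which are too large to be estimated are cancelled exactly, by symmetrization, conservation laws and a change of variables depending on the solution. In their problem these parts lose derivatives. In ours they lose powers of $T$.

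After the normal form reduction, an interaction of frequencies $\xi_i$ with signs $\si_i$ changes $\sum m(\xi)|\ha w(\xi)|^2$, where $w$ is the new unknown, through the factor $\sum\si_im(\xi_i)$. If the $\xi_i$ are spread out, we use two bilinear estimates. If they are clustered, as in a breather, the interaction does not decay in time. In that case, however, $\sum\si_i=\sum\si_i\xi_i=0$, so the factor vanishes when $m$ is affine on the cluster. We therefore construct a frequency variable $b(t,\xi)$ which is constant on every dense cluster, and use cutoffs which are functions of $b$. We take $b$ to be the slope of a convex envelope, because then the same cancellation applies to $\p_tb$ (Lemma \ref{lem_env}). This construction is the main new point. It bounds the bilinear norms at frequencies of density at most $\e^{-\ga}$ by an acceptable term plus $\e$ times the same norms at a slightly larger density. Finitely many iterations then absorb any power of $T$.

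Several tools come from elsewhere. The Hamiltonian form of the reduction is the classical Birkhoff scheme; see \cite{Ba}. The functional in Section \ref{sec_bil} is an interaction Morawetz functional \cite{CKSTT,PV}, and the use of its frequency localized versions for long time problems is due to Ifrim and Tataru \cite{IT1,IT2}. Contact points of convex envelopes are used as in the Alexandrov--Bakelman--Pucci method; see \cite{CC}. The highest frequencies are treated by a quasilinear normal form in the spirit of \cite{D12} and a variant of Alinhac's weighted energy method \cite{Al}.

We write $D=-i\p_x$ and $\LR\xi=(1+\xi^2)^{1/2}$. The norm $\|\cdot\|$ is that of $L^2(\T_\ell)$. We fix an even $\chi\in C_c^\infty((-2,2))$ equal to $1$ on $[-1,1]$.

\section{Notation and preliminary lemmas}

Until the end of Section \ref{sec_main}, $u$ is a smooth solution of \eqref{KG} on $[0,T]\times\T_\ell$ and
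\begin{equation}\label{boot}
1\le\ell\le\e^{-K},\qquad T\le\ell\e^{-2+\theta},\qquad \sup_{0\le t\le T}\|(u,\p_tu)(t)\|_{\cH^s}\le\e.
\end{equation}
Put $\tau=1/\ell$, $q=K+4$ and
\[
\La_0=\e^{-4q/s},\qquad \La_1=\La_0^{n_1},\qquad \La_2=\La_0\La_1,\qquad \La=\La_0\La_2,
\]
where $n_1\ge2$ is an absolute integer chosen in Section \ref{sec_high}. Thus $T\e^q\le\e^{2+\theta}$ and $\La_0^{-s/2}=\e^{2q}$.

The constant in $X\lesssim Y$ may depend on $K,\theta,s,F$. We write $X\lea Y$ if $X\lesssim\La_0^CY$ with $C$ depending only on $K$ and $\theta$, and \emph{not on $s$}. In particular, $\La\lea1$ and $\log(1/\e)\lea1$. In bounds for derivatives of symbols, $C$ may also depend on the order; only boundedly many orders are used. We take first $s$ large and then $\e$ small. Hence $X\lea\e^\eta$ with $\eta=\eta(K,\theta)>0$ implies $X\le\e^{\eta/2}$.

Frequencies belong to $\tau\Z$, and $\ha f$ is normalized by $\sum|\ha f(\xi)|^2=\|f\|^2$. For an interval $I$ we put $f_I=1_I(D)f$. For $\tau\le d\lea1$, let
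\[
\ka_d(x)=\frac d{1+d|x|},\qquad B_d(f,g)=\iint\ka_d(x-x')|f(x)|^2|g(x')|^2\,dx\,dx',
\]
where $|x|$ is the distance to $0$ in $\T_\ell$. Both are increasing in $d$.

\begin{lem}\label{lem_ker}
{\upshape(i)} We have $\|\ka_d\|_{L^1}\lea1$, $\ka_d*\ka_e\lea\ka_{\min\{d,e\}}$ and $\ka_d(x+y)\lea\LR y\ka_d(x)$.

{\upshape(ii)} If $m$ is supported in an interval of length $O(d)$ and has total variation $O(1)$, then $|m(D)f|\lesssim\ka_d*|f|$.

{\upshape(iii)} If $|f_1|\lea\ka_e*|f|$ and $|g_1|\lea\ka_{e'}*|g|$, then
\[
\|f_1g_1\|^2\lea B_e(f,g),\qquad B_d(f_1,g_1)\lea B_{\min\{d,e\}}(f,g).
\]
\end{lem}
\begin{proof}
The first and last bounds in (i) are immediate. For the second, bound one factor either by $\min\{d,e\}$, or by $2/|x|$ where its argument is at least $|x|/2$. Summation by parts gives (ii). For (iii), the Schwarz inequality gives $|f_1|^2\lea\ka_e*|f|^2$ and $|g_1|^2\lea\ka_{e'}*|g|^2$, and we apply (i).
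\end{proof}

For $\si\in\{\pm1\}^n$ and $\xi\in\R^n$, put $\Phi_\si(\xi)=\sum\si_i\LR{\xi_i}$. We call $\si$ \emph{balanced} if $\sum\si_i=0$. The \emph{hull} of $\xi$ is $[\min\xi_i,\max\xi_i]$, and $\Delta(\xi)$ is its length. Let $\Delta'(\xi)$ be the smallest diameter of a family of $n-1$ of the $\xi_i$. We recall the standard bound
\begin{equation}\label{three}
|\LR{\xi+\eta}\pm\LR\xi\pm\LR\eta|\gtrsim\LR\eta^{-1}\qquad(\xi,\eta\in\R),
\end{equation}
valid for all choices of signs.

\begin{lem}\label{lem_phase}
Let $3\le n\le r$.

{\upshape(i)} If $n\ge4$, there are two disjoint pairs of indices $\{i,i'\}$, each with $|\xi_i-\xi_{i'}|\ge\Delta'(\xi)$.

{\upshape(ii)} If $\si$ is balanced, then $\Delta(\xi)\le r\Delta'(\xi)+|\si\cdot\xi|$.

{\upshape(iii)} Let $\delta=c_r/\La$ with $c_r>0$ small. If $\si\cdot\xi=0$, $\max|\xi_i|\le2\La$ and $|\Phi_\si(\xi)|\le2\delta$, then $n\ge4$, and either $\si$ is balanced or $\Delta'(\xi)\ge\delta$.
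\end{lem}
\begin{proof}
For (i), order the $\xi_i$ increasingly and take $\{1,n-1\}$ and $\{2,n\}$. For the rest, assume that $\xi_1,\dots,\xi_{n-1}$ have diameter $\Delta'(\xi)$. If $\si$ is balanced, then $\sum_i\si_i(\xi_i-\xi_l)=\si\cdot\xi$ for each $l<n$, which gives (ii).

In (iii), $n=3$ is excluded by \eqref{three}. Suppose $\Delta'(\xi)<\delta$ and put $k=\sum_{i<n}\si_i$. Then
\[
\Phi_\si(\xi)=k\LR{\xi_1}+\si_n\LR{k\xi_1}+O(r\delta).
\]
If $k\si_n\ge0$, the main term has modulus at least $1$. If $|k|\ge2$, its modulus is at least $(k^2-1)/(|k|\LR{\xi_1}+\LR{k\xi_1})\gtrsim1/\La$. Hence $k=-\si_n$.
\end{proof}

\section{The normal form reduction}

Put $z=2^{-1/2}(\LR D^{1/2}u+i\LR D^{-1/2}\p_tu)$. Then
\begin{equation}\label{zeq}
i\p_tz=\LR Dz-2^{-1/2}\LR D^{-1/2}\cN(u).
\end{equation}
Let $z_\La=z_{[-2\La,2\La]}$ and $\om(\xi)=\e^{-1}\min\{\LR\xi,\La_2\}^{s+1/2}$. The weight $\om$ is nondecreasing in $|\xi|$, and
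\[
\om\ge\e^{-1},\qquad\om(2|\xi|+1)\lesssim\om(\xi),\qquad\|\om(D)z\|\lesssim1.
\]

\begin{defn}
Write $f^{+1}=f$ and $f^{-1}=\bar f$. The class $\cP_n$ consists of the real functionals $\sum_\si Z_\si(w,\dots,w)$ with
\[
Z_\si(f_1,\dots,f_n)=(2\pi\ell)^{1-n/2}\sum_{\si\cdot\xi=0}a_\si(\xi)\prod_{i=1}^n\ha f_i(\xi_i)^{\si_i},
\]
where $a_\si\in C^\infty(\R^n)$ is supported in $[-2\La,2\La]^n$ and $|\p^\alpha a_\si|\lea1$.
\end{defn}

Fourier inversion of $a_\si$ gives
\begin{equation}\label{kernel}
Z_\si(f_1,\dots,f_n)=\int_{\R^n}\int_{\T_\ell}\mathcal K_\si(y)\prod_if_i^{\si_i}(x+y_i)\,dx\,dy,
\end{equation}
with $\int\LR y^{2n}|\mathcal K_\si|\,dy\lea1$. We define $\p_{\bar w}Z$ by $dZ(w)[f]=2\operatorname{Re}\LR{\p_{\bar w}Z,f}$.

\begin{prop}\label{prop_NF}
There exist $r=r(K)$ and $w\in C^1([0,T];L^2)$, with spectrum in $[-2\La,2\La]$, such that
\begin{gather}
i\p_tw=\LR Dw+\p_{\bar w}Z(w)+R,\label{NF}\\
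\|\om(D)(w-z_\La)\|\lea\e,\qquad\|\om(D)R\|\lesssim\e^q.\label{NFerr}
\end{gather}
Here $Z\in\cP_4+\dots+\cP_r$, and its symbols are supported in $|\Phi_\si|\le2\delta$.
\end{prop}
\begin{proof}
Take $r=2q+1+8q(n_1+1)$, so that $\e^r\max\om\le\e^{2q}$. Let $F^{(r)}$ be the Taylor polynomial of $F$ of degree $r$, and put
\[
H_1(z)=\int F^{(r)}\big(\chi(D/\La)u,\chi(D/\La)\p_xu\big)\,dx,\qquad u=2^{-1/2}\LR D^{-1/2}(z+\bar z).
\]
Then $H_1\in\cP_3+\dots+\cP_r$. By \eqref{boot} and \eqref{zeq},
\[
i\p_tz_\La=\LR Dz_\La+\p_{\bar z}H_1(z_\La)+R_0,\qquad\|R_0\|\lesssim\e\La^{1-s}+\e^r.
\]
Since $\La_2^{s+1/2}\La^{1-s}\le\La^{3/2}\La_0^{-s}$, we have $\|R_0\|\max\om\lesssim\e^{2q}$.

The Poisson bracket maps $\cP_n\times\cP_{n'}$ to $\cP_{n+n'-2}$. The bracket with $H_0=\LR{\LR Dz,z}$ multiplies symbols by $i\Phi_\si$, up to a sign. For $G\in\cP_n$, Young's inequality and the properties of $\om$ give
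\begin{equation}\label{tame}
\|\om(D)\p_{\bar z}G(z)\|\lea\|z\|^{n-2}\|\om(D)z\|,
\end{equation}
and the corresponding multilinear bound holds without $\om$.

For $n=3,\dots,r$ in turn, let $a_\si$ be the symbols of degree $n$ of the current Hamiltonian. Compose it with the time one flow of the functional $G_n\in\cP_n$ with symbols
\[
\pm i\,\frac{1-\chi(\Phi_\si/\delta)}{\Phi_\si}\,a_\si.
\]
With the appropriate sign, this replaces $a_\si$ by $\chi(\Phi_\si/\delta)a_\si$ and leaves the lower degrees unchanged. The new Taylor terms are iterated brackets, so they stay in the classes $\cP_{n'}$. The cubic term disappears by Lemma \ref{lem_phase} (iii).

We work in the space of functions with spectrum in $[-2\La,2\La]$. All these flows, and the final vector field, are analytic in $(z,\bar z)$ and $\lea1$ on a complex $L^2$ ball whose inverse radius is $\lea1$. By Cauchy's estimates, the part of the vector field of degree at least $r$ is $\lea\e^r$ on a ball of radius $O(\e)$. Let $w$ be $z_\La$ in the new coordinates. The differential of the change of coordinates is bounded on $L^2$, so \eqref{NF} holds with $\|R\|\lea\|R_0\|+\e^r$. This gives the second bound in \eqref{NFerr}. The first follows from \eqref{tame}.
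\end{proof}

In particular, $\|\om(D)w\|\lesssim1$.

\section{Cancellation properties}

Let $\beta$ be a power of $2$ with $\delta/(400\La)<\beta\le\delta/(200\La)$. Put $d_0=\tau/\beta$ and $\cD=\{d_0,2d_0,\dots,d_*\}$, where $d_*$ is the first term of the sequence which is at least $16\La$. Then $\beta^{-1},d_*,\#\cD\lea1$ and $\beta d_*\le1$.

\begin{defn}
For $|\ze|\le3\La$ and $d\in\cD$, put
\[
f_d(t,\ze)=\max_{I,J}\,\om(I)^2\om(J)^2B_d(w_I,w_J)+\e^{q-2}1_{d=d_*},\qquad f=\sum_{d\in\cD}f_d.
\]
Here $\om(I)=\sup_I\om$, and $I,J\subset[\ze-d,\ze+d]$ run over the intervals of length at most $1$, subject to $\operatorname{dist}(I,J)\ge\beta d$ if $d>d_0$.
\end{defn}

For an integer $j$ with $|j|\le2\La+3$, put
\[
\mathcal W_j=\tau\Z\cap[j-10,j+10],\qquad\nu_j(t,\xi)=\om(j)^2|\ha w(t,\xi)|^2.
\]
For a time independent multiplier $m$, let $N_j(m)=\frac d{dt}\sum_\xi m\nu_j$. For $\ze\in\mathcal W_j$ we define a step and a kink by
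\[
(\mathsf s_\ze,\mathsf k_\ze)(\xi)=\begin{cases}(1_{\xi\ge\ze},\,(\xi-\ze)_+),&j\ge0,\\(-1_{\xi<\ze},\,(\ze-\xi)_+),&j<0.\end{cases}
\]
On their supports, $|\xi|\ge|j|-10$, and therefore $\om(\xi)\gtrsim\om(j)$.

\begin{prop}\label{prop_canc}
For $\ze,\ze_1,\ze_2\in\mathcal W_j$ with $L=\ze_2-\ze_1>0$, we have
\begin{align}
|N_j(\mathsf s_\ze)|&\lea\e^2f(\ze),\label{c1}\\
|N_j(\mathsf k_\ze)|&\lea\e^2\sum_ddf_d(\ze),\label{c2}\\
|N_j(\mathsf k_{\ze_1}-\mathsf k_{\ze_2})|&\lea\e^2\sum_d\min\{d,L\}\big(f_d(\ze_1)+f_d(\ze_2)\big).\label{c3}
\end{align}
\end{prop}

The proof uses the following decomposition. Put $Q_d(\ze)=[\ze-d,\ze+d)^n$. When $\si$ is balanced, we cut $Q_{d_0}(\ze)$ into cubes of side $\beta d_0$, and $Q_d(\ze)\setminus Q_{d/2}(\ze)$ into cubes of side $\beta d$ for each $d>d_0$ in $\cD$. When $\si$ is not balanced, we cut all of $Q_{d_*}(\ze)$ into cubes of side $\beta d_*$. A cube of side $\beta d$ so obtained is a \emph{box of scale $d$ about $\ze$}. The number of boxes is $\lea1$.

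\begin{lem}\label{lem_box}
Let $Z_\si$ be a term of $Z$, and let a product of intervals $I_1\times\dots\times I_n$ lie in a box of scale $d$ about $\ze$. Assume that it contains a point $\xi$ with $|\si\cdot\xi|\le\beta d$ and $\max|\xi_i|\ge|\ze|-20$, and that one of the following holds:

{\upshape(a)} $\si$ is balanced, and the hull of $\xi$ is within distance $d/8$ of $\ze$;

{\upshape(b)} $\si$ is not balanced, and $\max|\xi_i-\xi_i'|\le\delta/4$ for some $\xi'\in\supp a_\si$ with $\si\cdot\xi'=0$.

\noindent If $|g_i|\lea\ka_d*|w_{I_i}|$ for all $i$, then
\[
\om(\ze)^2\int\prod_i|g_i(x+y_i)|\,dx\lea\LR y^n\e^2f_d(\ze).
\]
In particular, $\om(\ze)^2|Z_\si(g_1,\dots,g_n)|\lea\e^2f_d(\ze)$.
\end{lem}
\begin{proof}
Let $d>d_0$. In case (a) we have $\Delta(\xi)\ge3d/8$, so $\Delta'(\xi)\ge3\beta d$ by Lemma \ref{lem_phase} (ii). In case (b), Lemma \ref{lem_phase} (iii) gives $\Delta'(\xi)\ge\delta/2\ge3\beta d$. Hence two disjoint pairs of the $I_i$ are admissible in the definition of $f_d(\ze)$. For $d=d_0$ every pair is admissible.

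Remove the translations by Lemma \ref{lem_ker} (i). Estimate the two pairs in $L^2$ by Lemma \ref{lem_ker} (iii), and the other factors by $\|g_i\|_{L^\infty}\lea\om(I_i)^{-1}$. The integral is then $\lea\LR y^nf_d(\ze)\prod\om(I_i)^{-1}$. Since $|\si\cdot\xi|\le1$, the two largest $\LR{\xi_i}$ are comparable, so two of the $\om(I_i)$ are $\gtrsim\om(\ze)$. The other $n-2\ge2$ are at least $\e^{-1}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_canc}]
For a self-adjoint operator $\mathcal A$, the contribution of $Z$ to $\frac d{dt}\LR{\mathcal Aw,w}$ is
\begin{equation}\label{bracket}
dZ(w)[i\mathcal Aw]=i\sum_\si\sum_l\si_lZ_\si(w,\dots,\mathcal Aw,\dots,w),
\end{equation}
with $\mathcal Aw$ in the $l$-th place. For $\mathcal A=m(D)$, the symbol is $ia_\si(\xi)\sum_l\si_lm(\xi_l)$. If $\si$ is balanced and $\si\cdot\xi=0$, then
\begin{equation}\label{cancel}
\sum_l\si_lm(\xi_l)=0\quad\text{whenever $m$ is affine on the hull of $\xi$.}
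\end{equation}

Take $m=\mathsf s_\ze$ or $\mathsf k_\ze$ and decompose into boxes about $\ze$. By \eqref{cancel}, every box on which the symbol does not vanish identically satisfies the assumptions of Lemma \ref{lem_box}. On a box of scale $d$, the multiplier $m1_{I_l}$ has variation $O(1)$ or $O(d)$, respectively. By \eqref{NFerr}, the contribution of $R$ is covered by the term $\e^{q-2}$ in $f_{d_*}$. This proves \eqref{c1} and \eqref{c2}.

Now take $m=\mathsf k_{\ze_1}-\mathsf k_{\ze_2}$, which has size and variation $L$ and is constant on each side of $[\ze_1,\ze_2]$. The same argument treats $R$, the unbalanced terms, and the boxes of scale $d\ge8L$ about $\ze_1$. If anything remains, it is a balanced sum over one cube $Q_{d_1}(\ze_1)$ with $4L\le d_1<8L$. On this cube we treat $\mathsf k_{\ze_1}$ and $\mathsf k_{\ze_2}$ separately, as in \eqref{c2}, by intersecting the cube with the boxes about $\ze_1$ and $\ze_2$, respectively. Only scales $d\lesssim L$ occur, and \eqref{c3} follows.
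\end{proof}

We shall only apply Proposition \ref{prop_canc} at points of the following kind.

\begin{defn}
Let $\theta/16\le\ga\le\theta/8$. A frequency $\ze$ with $|\ze|\le3\La$ is \emph{$\ga$-good} at time $t$ if
\[
\om(\ze)^2\sum_{|\xi-\ze|\le e}|\ha w(t,\xi)|^2\le\e^{-\ga}e\qquad\text{for }\tau\le e\le30.
\]
The inequality is automatic for $e\ge1$. We put
\[
\Theta^\ga(t)=\sum_{d\in\cD}d\sum_{k\in\Z}\max\big\{f_d(t,\ze):\ze\in[kd,(k+1)d)\text{ is $\ga$-good at time }t\big\},
\]
with $\max\emptyset=0$.
\end{defn}

We now define the new frequency variable. Let $\la=c\,\e^{-\ga}$, where $c>0$ is a small constant. For $\ze\in\mathcal W_j$, put
\[
U(t,\ze)=\sum_\xi\mathsf k_\ze(\xi)\nu_j(t,\xi),\qquad H(t,\ze)=\frac{\ze^2}2-\frac{U(t,\ze)}\la.
\]
Let $\ti H(t,\cdot)$ be the largest convex function on $\mathcal W_j$ below $H(t,\cdot)$. Except at the last point of $\mathcal W_j$, define
\[
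b_j(t,\xi)=\tau^{-1}\big(\ti H(t,\xi+\tau)-\ti H(t,\xi)\big).
\]
A point where $\ti H=H$ is a \emph{contact point}. The endpoints of $\mathcal W_j$ are contact points. If $\ze_1<\ze_2$ are consecutive contact points, we call $[\ze_1,\ze_2)$ a \emph{gap}, even when $\ze_2=\ze_1+\tau$.

\begin{lem}\label{lem_env}
Write $b=b_j$.

{\upshape(i)} The function $b$ is nondecreasing and constant on each gap. For $\xi\le\xi'$,
\begin{equation}\label{star}
\xi'-\xi-\frac1\la\sum_{b(\xi)\le b(\eta)\le b(\xi')}\nu_j(\eta)\le b(\xi')-b(\xi)\le\xi'-\xi.
\end{equation}
The lengths of the gaps and $|b(\xi)-\xi|$ are at most $\tau+O(\la^{-1})$.

{\upshape(ii)} Every contact point with $|\ze-j|\le6$ is $\ga$-good.

{\upshape(iii)} The function $\ti H$ is Lipschitz in $t$. For almost every $t$, $\p_t\ti H$ equals $\p_tH$ at the contact points and is affine between them. Moreover,
\begin{equation}\label{bdot}
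\la\tau\sum_{|\xi-j|\le4}|\p_tb(t,\xi)|\lea\e^2\Theta^\ga(t).
\end{equation}
\end{lem}
\begin{proof}
(i) The slope $b^0(\xi)=\tau^{-1}(H(\xi+\tau)-H(\xi))$ satisfies
\[
b^0(\xi)=\xi+\tau/2+O(\la^{-1}),\qquad b^0(\xi)-b^0(\xi-\tau)=\tau-\nu_j(\xi)/\la.
\]
The second difference of $\ti H$ vanishes off the contact set, and on that set it is at most the second difference of $H$. Hence $0\le b(\xi)-b(\xi-\tau)\le\tau$. On a gap $[\ze_1,\ze_2)$, the inequality $H\ge\ti H$ gives
\[
b^0(\ze_2-\tau)\le b\le b^0(\ze_1).
\]
This proves the last assertion of (i). Next let $\ze_1$ be the left end of the gap of $\xi$, and $\ze_2$ the right end of the gap of $\xi'$. Then
\[
b(\xi')-b(\xi)\ge b^0(\ze_2-\tau)-b^0(\ze_1)=\ze_2-\tau-\ze_1-\frac1\la\sum_{\ze_1<\eta<\ze_2}\nu_j(\eta),
\]
which gives the lower bound in \eqref{star}.

(ii) For $\tau\le e\le1$, choose $a\in\tau\Z\cap[2e,3e]$. At a contact point, $H(\ze+a)+H(\ze-a)\ge2H(\ze)$, that is,
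\[
\sum_\xi(a-|\xi-\ze|)_+\nu_j(\xi)\le\la a^2.
\]
Thus $\sum_{|\xi-\ze|\le e}\nu_j\le9\la e$. This suffices when $c$ is small.

(iii) Taking the envelope does not increase distances in the supremum norm, so $\ti H$ is Lipschitz in $t$. Let $t\in(0,T)$ be a point of differentiability. At a contact point, $H-\ti H$ attains its minimum in time, so its derivative vanishes. At any other point, the second difference of $\ti H$ vanishes for all nearby times. This proves the description of $\p_t\ti H$.

Consequently $\p_tb$ is constant on a gap $[\ze_1,\ze_2)$ of length $L$, and there
\[
\la L\,\p_tb=N_j(\mathsf k_{\ze_1}-\mathsf k_{\ze_2}).
\]
We apply \eqref{c3}. By (i) and (ii), the gaps which occur in \eqref{bdot} have $\ga$-good endpoints. The sum of $\min\{d,L\}$ over the gaps with an endpoint in a given interval of length $d$ is at most $3d$. This yields \eqref{bdot}.
\end{proof}

\section{Bilinear estimates}\label{sec_bil}

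The goal of this section is the following bound.

\begin{prop}\label{prop_bil}
We have $\e^2\int_0^T\Theta^{\theta/16}\,dt\lea\e^{3\theta/4}$.
\end{prop}

We need two lemmas. Fix $\ga'\in[\theta/16,\theta/8]$, and construct the functions $b_j$ with $\la=c\,\e^{-\ga'}$. Fix $d\in\cD$, put $h=\beta^3d$, and assume $h\ge16\tau$. Then $d_0<d\le32\La$ and $h\ll\delta$. Let $\vartheta(y)=\cos^2(\pi y/2)1_{|y|\le1}$, so that $\sum_k\vartheta(\cdot-k)=1$. For integers $k$ with $|kh-j|\le3$, define
\[
m_{j,k}(t,\xi)=\vartheta\big(b_j(t,\xi)/h-k\big),
\]
extended by zero outside the domain of $b_j$.

By Lemma \ref{lem_env}, $m=m_{j,k}$ is supported in an interval inside $[j-4,j+4]$. Its jumps $\nabla m(\ze)=m(\ze)-m(\ze-\tau)$ occur only at $\ga'$-good points, and $1\le\sum|\nabla m|\le2$. Moreover, $m=\sum_\ze\nabla m(\ze)\mathsf s_\ze$. Put
\[
\cC(m)=\e^2\sum_\ze|\nabla m(\ze)|f(\ze)+\la\tau\sum_\xi|\p_tm(\xi)|.
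\]

\begin{lem}\label{lem_cost}
For almost every $t$ and $m=m_{j,k}$,
\begin{gather}
\sum_{j',k'}\cC(m_{j',k'})\lea h^{-1}\e^2\Theta^{\ga'},\label{cost1}\\
\sum_\xi|\p_tm(\xi)|\sum_{|p|\le4h}\frac{\tau}{\tau+|p|}\nu_j(\xi+p)+\Big|\frac d{dt}\sum_\xi m\nu_j\Big|\lea\cC(m).\label{cost2}
\end{gather}
\end{lem}
\begin{proof}
We have $\sum_k|\nabla m_{j,k}|\lesssim\tau/h$ and $\sum_k|\p_tm_{j,k}|\lesssim|\p_tb_j|/h$. Thus \eqref{cost1} follows from the definition of $\Theta^{\ga'}$ and \eqref{bdot}.

For \eqref{cost2}, consider a gap of length $L$ on which the constant $\p_tm$ is nonzero. Its endpoints are $\ga'$-good. Hence the sum of $\tau(\tau+|p|)^{-1}\nu_j(\xi+p)$ over $\xi$ in the gap and $\tau+|p|\sim P$ is
\[
\lesssim P^{-1}\min\{L,P\}\cdot\la\max\{L,P\}=\la L.
\]
Summing over dyadic $P$ and over the gaps bounds the first term. The second is bounded by the first and \eqref{c1}.
\end{proof}

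Let $m_i=m_{j_i,k_i}$ and $v_i=\om(j_i)m_i(t,D)w$ for $i=1,2$. Put
\begin{gather*}
S(x)=\frac1{2\pi\ell}\sum_{0<|p|\le4h}\frac{e^{ipx}}{ip},\\
\cI(t)=\iint(\ka_h*S)(x-x')|v_1(x)|^2|v_2(x')|^2\,dx\,dx'.
\end{gather*}
The sum of the moduli of the coefficients of $S$ is $\lea1$. By this and summation by parts,
\begin{equation}\label{Shigh}
|1_{|D|>e}S|\lea e^{-1}\ka_e\qquad(e\ge\tau).
\end{equation}

\begin{lem}\label{lem_mor}
Consider the times at which the supports $S_i$ of $m_i$ satisfy
\begin{equation}\label{config}
\operatorname{diam}S_i\le4h,\qquad\|v_i\|^2\le2\la h,\qquad\operatorname{dist}(S_1,S_2)\ge\beta d/4.
\end{equation}
At these times $|\cI|\lea(\la h)^2$. At almost all of them,
\[
\La^{-3}\beta d\,B_h(v_1,v_2)\lesssim\pm\cI'+\mathcal E,\qquad0\le\mathcal E\lea\tau(\la h)^2+\la h\big(\cC(m_1)+\cC(m_2)\big).
\]
The sign is $+$ if $S_1$ lies to the right of $S_2$, and $-$ otherwise.
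\end{lem}
\begin{proof}
The bound on $\cI$ is clear. We estimate the contributions to $\cI'$ in turn.

(I) \emph{The linear flow.} Choose $\xi_i^0\in S_i$ and put $V_i=\xi_i^0/\LR{\xi_i^0}$. The linear part of $\p_t|v_i|^2$ is $-\p_x(V_i|v_i|^2+J_i)$, where $J_i$ is the sesquilinear expression in $v_i$ with symbol
\[
\frac{\LR\xi-\LR\eta}{\xi-\eta}-V_i.
\]
After a smooth localization to $|\xi-\xi_i^0|,|\eta-\xi_i^0|\lesssim h$, this symbol is $h$ times a bump function at scale $h$. Hence
\[
|J_i(x)|\lesssim h\int_\R h\LR{hy}^{-3}|v_i(x+y)|^2dy.
\]
On functions with spectrum in $[-4h,4h]$, convolution with $\p_xS$ subtracts the mean. Since $\ka_h(x+y)\le(1+h|y|)\ka_h(x)$, the linear contribution is
\[
\big(V_1-V_2+O(h)\big)B_h(v_1,v_2)
\]
up to a term which is $\lea\tau(\la h)^2$. Finally, $\pm(V_1-V_2)\gtrsim\La^{-3}\beta d\gg h$.

By symmetry, it remains to consider the other terms of $\p_tv_1$. Write $m=m_1$, $\om_1=\om(j_1)$ and
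\[
E=\ka_h*|v_2|^2,\qquad W=S*E.
\]
The function $W$ is real, its spectrum lies in $0<|p|\le4h$, and its coefficient $W_p$ of $e^{ipx}$ satisfies $|W_p|\lea\la h\tau/|p|$. In particular, every frequency truncation of $W$ is $\lea\la h$ in $L^\infty$. Let $\ze_0$ minimize $f$ among the jumps of $m$. Then $\e^2f(\ze_0)\le\cC(m)$.

(II) \emph{The terms containing $\p_tm$ or $R$.} The former is
\[
\lea\om_1^2\sum_{\xi,p}|W_p||\p_tm(\xi)||\ha w(\xi)||\ha w(\xi+p)|\lea\la h\,\cC(m)
\]
by \eqref{cost2}. The latter is $\lea\la h\e^q\le\la h\,\cC(m)$.

(III) \emph{The separated nonlinear terms.} The nonlinear contribution is $\om_1^2$ times \eqref{bracket} with $\mathcal A=m(D)Wm(D)$. We decompose the frequencies $\xi$ of the $n$ copies of $w$ into boxes about $\ze_0$. In a nonzero term, $|\si\cdot\xi|\le4h$ and $|\xi_l-\ze_0|\le5h$. Also $|\mathcal Aw_I|\lea\la h\,\ka_h*|w_I|$. Put $e_1=8h/\beta\in\cD$. Lemma \ref{lem_box} applies to all unbalanced terms, and to the balanced terms on boxes of scale greater than $e_1$. Their sum is $\lea\la h\e^2f(\ze_0)$.

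(IV) \emph{The clustered nonlinear terms.} We are left with the balanced terms in which every $w$ is replaced by $w^*=w_{S^*}$, where $S^*=[\ze_0-e_1,\ze_0+e_1)$. Since $e_1=8\beta^2d\ll\beta d$, the pair $(S^*,S_2)$ is admissible for $f_e(\ze_0)$, where $e$ is the least element of $\cD$ with $e\ge2\operatorname{dist}(S_1,S_2)$. Thus
\begin{equation}\label{pair}
\om_1^2\int E|w^*|^2dx=B_h(\om_1w^*,v_2)\lea f(\ze_0).
\end{equation}

We first record an estimate which uses no separation. Suppose that $I_1,\dots,I_n\subset S^*$ lie within distance $O(e)$ of a jump of $m$, where $\tau\le e\lesssim e_1$. Let $g_i=\mu_i(D)w_{I_i}$ for $i\ne l$, and $g_l=\mu_0(D)(\ti W\mu_l(D)w_{I_l})$. Here the $\mu_i$ have variation $O(1)$ and supports of diameter $\lea1$, and $|\ti W|\le\alpha E$. Then
\begin{equation}\label{six}
\om_1^2\int\prod_i|g_i(x+y_i)|\,dx\lea\LR y^n\alpha\la e^2\e^2f(\ze_0).
\end{equation}
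Indeed, the jump is $\ga'$-good, so $\|g_i\|_{L^\infty}\lea\e\la^{1/2}e$ for $i\ne l$ by Bernstein's inequality. We use this for two factors, and the bound $\lea1$ for $n-4$ further factors with $i\ne l$. By the Schwarz inequality and Lemma \ref{lem_ker}, the integral of the product of $g_l$ and the last factor is $\lea\LR y^2\alpha\int E|w^*|^2$. Now \eqref{pair} gives \eqref{six}.

Write the $l$-th term of \eqref{bracket} in the form \eqref{kernel}, and replace $W$ in it by $W(\cdot-y_l)$. Since $\ka_h\gtrsim\tau$, we have $|\p_xW|\lea E$, and hence $|W-W(\cdot-y_l)|\lea\LR y^2E$. By \eqref{six} with $e=e_1\lea h$, the error is $\lea\la h\e^2f(\ze_0)$. After the replacement, the sum over $l$ has the symbol
\[
iW_p\,a_\si(\xi)\sum_l\si_lm(\xi_l)m(\xi_l+\si_lp),\qquad\si\cdot\xi+p=0.
\]
Since $\si$ is balanced, the last sum equals
\[
\sum_l\si_l\Big\{m(\xi_l)\big[m(\xi_l+\si_lp)-m(\xi_1)\big]+m(\xi_1)\big[m(\xi_l)-m(\xi_1)\big]\Big\}.
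\]
In the square brackets we substitute $m=\sum_\ze\nabla m(\ze)\mathsf s_\ze$. For a fixed jump $\ze$, we intersect $(S^*)^n$ with the boxes about $\ze$. Their scales satisfy $e\lesssim e_1$. On a box of scale $e$ we split $W$ into the parts $|p|\le\beta e$ and $|p|>\beta e$. Each resulting term is an integral against $\mathcal K_\si$ of a product of the type in \eqref{six}, where $\ti W$ is a translate of one of the two parts.

For the first part, a square bracket vanishes unless the hull of $\xi$ is within distance $\beta e$ of $\ze$. All multipliers may be restricted to intervals of length $O(e)$. Thus Lemma \ref{lem_box} (a) gives the bound $\la h\e^2f(\ze)$.

For the second part, \eqref{Shigh} gives $|\ti W|\lea\LR ye^{-1}E$. Then \eqref{six} gives the bound $\la e\,\e^2f(\ze_0)\lea\la h\e^2f(\ze_0)$.

We multiply by $|\nabla m(\ze)|$ and sum over $\ze$. The total is $\lea\la h\,\cC(m)$.
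\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_bil}]
Let $\ga<\ga'$ belong to $[\theta/16,\theta/8]$, with $\ga'-\ga=\theta/(16(K+2))$, and let $\la=c\,\e^{-\ga'}$. We claim that
\begin{equation}\label{rec}
\int_0^T\Theta^\ga dt\lea\la^2(1+\tau T)+\la\e^2\int_0^T\Theta^{\ga'}dt.
\end{equation}
The coefficient of the last integral, including the implicit factor, is at most $\e$. The first term is $\lea\e^{-2+3\theta/4}$. Moreover, $f_d\lea1$, so $\int_0^T\Theta^{\theta/8}dt\lea\e^{-K-2}$. Hence $K+2$ applications of \eqref{rec} prove the proposition.

To prove \eqref{rec}, we treat each $d\in\cD$ separately. The term $\e^{q-2}$ contributes $\lea1$, and we omit it from $f_d$ below. If $h=\beta^3d<16\tau$, then $f_d\lesssim d\lea\tau$, which is acceptable. Assume therefore $h\ge16\tau$.

Take $\Psi\in C^1([0,\infty);[0,1])$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $|kh-j|\le2$, put
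\[
\psi_{j,k}(t)=\Psi\Big(\frac1{\la h}\sum_\xi(m_{j,k-1}+m_{j,k}+m_{j,k+1})\nu_j\Big),\qquad v_{j,k}=\om(j)m_{j,k}(t,D)w.
\]
The three cutoffs add up to $1$ on the support of $m_{j,k}$. By \eqref{star}, the first two conditions in \eqref{config} hold for $m_{j,k}$ whenever the argument of $\Psi$ is at most $2$.

Call $(j,k)$ and $(j',k')$ \emph{partners} if
\[
\beta d/2\le|k-k'|h\le3d,\qquad\text{and $j=j'$ in case $d\le1$.}
\]
At all times, the supports of the cutoffs of two partners are at distance at least $\beta d/4$, in the order given by $k$ and $k'$. For $d\le1$ this follows from the upper bound in \eqref{star}. For $d>1$ we have $\la h\gg1$, so it follows from $|b_j(\xi)-\xi|\le h$.

Multiply the inequality of Lemma \ref{lem_mor} by $\psi_{j,k}\psi_{j',k'}$ and integrate by parts in time. By \eqref{cost2},
\[
|\p_t\psi_{j,k}|\lea(\la h)^{-1}\sum_{|i|\le1}\cC(m_{j,k+i}).
\]
There are $\lea h^{-1}$ indices $(j,k)$, and each has $\lea1$ partners. Hence \eqref{cost1} gives
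\begin{equation}\label{sumpairs}
d\int_0^T\sum_{\text{partners}}\psi_{j,k}\psi_{j',k'}B_h(v_{j,k},v_{j',k'})\,dt\lea\la^2(1+\tau T)+\la\e^2\int_0^T\Theta^{\ga'}dt.
\end{equation}

It remains to compare the left side with $\Theta^\ga$. Let $\ze$ be $\ga$-good at time $t$, and let $I,J\subset[-2\La,2\La]$ be admissible for $f_d(t,\ze)$.

Suppose $d\le1$, and let $j=j'$ be an integer nearest to $\ze$. By \eqref{star} and the goodness of $\ze$, the diameter $a$ of the interval $\{\xi:|b_j(\xi)-b_j(\ze)|\le2d\}$ satisfies
\[
a\le4d+O(\e^{\ga'-\ga})\max\{a,\tau\}.
\]
Thus $a\le5d$, and the sum of $\nu_j$ over this interval is $O(\e^{-\ga}d)$, which is at most $\la h$. It follows that $\psi_{j,k}=1$ whenever the support of $m_{j,k}$ meets $I\cup J$. By \eqref{star} again, $\operatorname{dist}(b_j(I),b_j(J))\ge\beta d-h$. So a cutoff meeting $I$ and a cutoff meeting $J$ are partners.

If $d>1$, choose integers $j,j'$ with $I\subset[j-1,j+1]$ and $J\subset[j'-1,j'+1]$. The same two conclusions hold, since $\la h\gg1$ and $b_j,b_{j'}$ are within $h$ of the identity.

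In both cases, $\om(j)w_I=\sum_k(v_{j,k})_I$ with $\lea1$ terms, and $|(v_{j,k})_I|\lesssim\ka_h*|v_{j,k}|$. The same holds for $J$. Lemma \ref{lem_ker} (iii) now gives
\[
f_d(t,\ze)\lea\sum\psi_{j,k}\psi_{j',k'}B_h(v_{j,k},v_{j',k'}),
\]
where the sum is over the partners whose supports meet $[\ze-d,\ze+d]$. When $\psi_{j,k}\ne0$, the support of $m_{j,k}$ has diameter at most $4h$. Each pair is therefore used for only $O(1)$ of the intervals of length $d$ in the definition of $\Theta^\ga$. Thus \eqref{sumpairs} implies \eqref{rec}.
\end{proof}

\section{High frequency estimates}\label{sec_high}

The frequencies above $\La_2$ require an argument without loss of derivatives. Put
\[
\varpi(\xi)=\LR\xi^{2s}(\La_2^2+\xi^2)^{-s/2},\qquad y=\varpi(D)u.
\]
Then $\varpi\le\min\{\LR\xi^s,\La_2^{-s}\LR\xi^{2s}\}$ and $|\varpi^{(k)}|\lesssim\LR\xi^{-k}\varpi$. For $|\xi|\ge\La_2$ we have $\varpi\sim\LR\xi^s$.

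\begin{prop}\label{prop_high}
If $n_1$ is large enough, then for $0\le t\le T$,
\[
\|(y,\p_ty)(t)\|_{\cH^0}^2\lesssim\|(y,\p_ty)(0)\|_{\cH^0}^2+\e^{2+\theta/2}.
\]
\end{prop}

In this section the exponent in $\lea$ is absolute and does not depend on $n_1$. A term is \emph{negligible} if it is $O(\e^q)$ in $L^2$. We write $g^\flat=\chi(D/\La_0)g$ and $g^\sharp=g-g^\flat$.

The density \eqref{dens} satisfies $\p_t\mathfrak e=\p_x\mathfrak j$ with $\mathfrak j=\p_tu\,(\p_xu+F_2)$. Let $\phi(x)=\LR x^{-2}$ and
\[
\rho=\phi*\mathfrak e+\e^{2q},
\]
where the convolution is taken on $\R$. Then
\[
\|\rho\|_{L^1\cap L^\infty(\T_\ell)}\lesssim\e^2,\qquad|\p_x^k\rho|\lesssim\rho,\qquad\rho(x)\lesssim\LR{x-x'}^2\rho(x').
\]
For bounded $k$ and $g=u$ or $\p_tu$, we have $|\p_x^kg^\flat|^2\lea\phi*g^2\lesssim\rho$ and $|\p_x^kg^\sharp|\lesssim\e^{2q}$. In particular, $\phi*(\p_xu)^2\lea\phi*u^2+\e^{2q}$. Since
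\[
\mathfrak e\pm\mathfrak j=\tfrac12(\p_tu\pm\p_xu)^2+\tfrac12u^2+O(\e)\mathfrak e,
\]
we obtain
\begin{equation}\label{coer}
\rho\lea\phi*(\mathfrak e\pm\mathfrak j)+\e^{2q}.
\end{equation}

Let $S_k^m$ be the class of symbols, periodic in $x$, with
\[
|\p_x^a\p_\xi^{a'}A(x,\xi)|\lea\rho(x)^{k/2}\LR\xi^{m-a'}
\]
up to a sufficiently large absolute order. The weight $\rho$ is uniformly admissible for the metric $dx^2+\LR\xi^{-2}d\xi^2$. We use the following facts from the calculus in \cite[Sections 18.5 and 18.6]{Ho}, each of which involves finitely many seminorms. Under composition the indices add, and a commutator gains one order in $\xi$. Operators in $\Op S_0^0$ are bounded on $L^2$; by the decay of their kernels off the diagonal, this holds on $\T_\ell$ uniformly in $\ell$. Conjugation by $\rho^{1/2}$ then shows that operators in $\Op S_1^0$ have norm $\lea\e$ on $L^2(dx)$ and on $L^2(\rho\,dx)$, and that
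\begin{equation}\label{S2}
|\LR{Ag_1,g_2}|\lea\|\rho^{1/2}g_1\|\,\|\rho^{1/2}g_2\|\qquad(A\in\Op S_2^0).
\end{equation}

Let $\cL^m\subset S_1^m$ consist of the symbols
\[
\big(\mathfrak q_+(D,\xi)z+\mathfrak q_-(D,\xi)\bar z\big)(x),
\]
where $\mathfrak q_\pm(\eta,\xi)$ are independent of $t$, are supported in $|\eta|\le2\La_0$, and satisfy $|\p_\eta^a\p_\xi^{a'}\mathfrak q_\pm|\lea\LR\xi^{m-a'}$. Consider a smooth function of boundedly many $x$-derivatives of $u$, $\p_tu$ and $u^\flat$ which vanishes at the origin. By Taylor's formula and the pointwise bounds above, it belongs to $\cL^0+S_2^0$. Finally, put
\[
\mathsf c=(1+F_{22}(u,\p_xu))^{1/2},\quad\cT=\tfrac12(\mathsf c\LR D+\LR D\mathsf c),\quad Y=\mathsf c\LR Dy+i\p_ty.
\]

\begin{lem}\label{lem_diag}
There exist $G_1\in\Op\cL^0$ and $G_2\in\Op\cL^{-1}$ such that $\ti Y=Y+G_1Y+G_2\bar Y$ satisfies
\begin{equation}\label{Yeq}
\p_t\ti Y+i\cT\ti Y=A_3Y+A_4\bar Y+\text{negligible},\qquad A_3,A_4\in\Op S_2^0.
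\end{equation}
\end{lem}
\begin{proof}
We have $\cN(u)=(\mathsf c^2-1)\p_x^2u+F_{12}\p_xu-F_1$. By the mean value formula,
\[
\cN(u)=\cN(u^\flat)+\sum_{i=0}^2a_i\p_x^iu^\sharp,\qquad a_2=\mathsf c^2-1.
\]
Here $a_0,a_1$ are smooth functions of $(u,\p_xu,u^\flat,\p_xu^\flat,\p_x^2u^\flat)$ which vanish at the origin. Moser's estimates give $\|a_i\|_{H^s}\lesssim\La_0\e$ and
\[
\|\varpi(D)\cN(u^\flat)\|+\|\varpi(D)\p_x^2u^\flat\|\lesssim\La_2^{-s}\|u^\flat\|_{H^{2s+2}}\lesssim\La_0\La_1^{-s}.
\]
So these two terms are negligible. The $H^4$ norms of $a_i^\sharp$ and $u^\sharp$ are $O(\La_0^{5-s})$. Together with the inequalities
\[
\varpi(\xi+\eta)\lesssim\LR\xi^s+\LR\eta^s,\qquad|\varpi(\xi+\eta)-\varpi(\xi)|\lesssim|\eta|(\LR\xi+\LR\eta)^{s-1},
\]
this shows that $[\varpi(D),a_2^\sharp]\p_x^2u^\sharp$ and $\varpi(D)(a_i^\sharp\p_x^iu^\sharp)$, $i=0,1$, are negligible. Up to negligible terms, therefore,
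\[
\varpi(D)\cN(u)=a_2\p_x^2y+[\varpi(D),a_2^\flat]\p_x^2u^\sharp+\sum_{i=0,1}\varpi(D)(a_i^\flat\p_x^iu^\sharp).
\]

In the last three terms, the frequency $\eta$ of the coefficient and the frequency $\xi$ of $u^\sharp$ satisfy $|\eta|\le2\La_0\le2|\xi|$. In that region $\varpi(\xi+\eta)/\varpi(\xi)-1$ is a symbol of order $-1$ in $\xi$ with seminorms $\lea1$. Hence, up to negligible terms,
\[
\p_t^2y=-\mathsf c^2\LR D^2y+A\LR Dy,\qquad A\in\Op(\cL^0+S_2^0).
\]
The operators $\p_t\mathsf c$ and $[\LR D,\mathsf c]$ belong to the same class, and $\LR Dy=\mathsf c^{-1}\operatorname{Re}Y$. Thus
\[
\p_tY+i\cT Y=A_1Y+A_2\bar Y+\text{negligible},\qquad A_1,A_2\in\Op(\cL^0+S_2^0).
\]

Let $\mathfrak q_{1,\pm}$ and $\mathfrak q_{2,\pm}$ define the $\cL^0$ parts of $A_1$ and $A_2$. We define $G_1$ and $G_2$ by
\[
\frac{i\mathfrak q_{1,\pm}(\eta,\xi)}{\LR{\xi+\eta}-\LR\xi\mp\LR\eta}\qquad\text{and}\qquad\frac{i\mathfrak q_{2,\pm}(\eta,\xi)}{\LR{\xi+\eta}+\LR\xi\mp\LR\eta}.
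\]
They have the required orders by \eqref{three}, since the second denominator is $\gtrsim\LR\xi$ for $|\xi|\gg\La_0$. By \eqref{zeq} and $|\cN(u)|\lea\rho$, the operators
\[
A_1+\p_tG_1+i[\LR D,G_1],\qquad A_2+\p_tG_2+i\LR DG_2+iG_2\LR D
\]
belong to $\Op S_2^0$. Since $\cT-\LR D\in\Op S_1^1$, its commutator with $G_1$ and its products with $G_2$ also belong to $\Op S_2^0$. So do the products of the $G_i$ with $A_1,A_2$ and their conjugates. This proves \eqref{Yeq}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_high}]
Let $\chi_\pm(\xi)=1_{\pm\xi>0}(1-\chi(\xi/\La_1))$ and $Y_\pm=\chi_\pm(D)\ti Y$. For $|\xi|\lesssim\La_1$ we have $\varpi\lesssim\La_0^{-s}\LR\xi^s$. The operators $\mathsf c^\flat,G_1,G_2$ shift $|\xi|$ by $O(\La_0)$, and $\|\mathsf c^\sharp\|_{H^4}\lesssim\e^{2q}$. Hence the part of $\ti Y$ with $|\xi|\le4\La_1$ is negligible, and so is $[\cT,\chi_\pm(D)]\ti Y$. Therefore $Y_\pm$ satisfy equations of the form \eqref{Yeq}, and
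\[
\|\rho^{1/2}Y_\pm\|\lesssim\|\rho^{1/2}Y\|\lesssim\|\rho^{1/2}Y_+\|+\|\rho^{1/2}Y_-\|+\e^q.
\]

Let $W(t,\cdot)$ have mean zero, with $\p_xW$ equal to $\phi*\mathfrak e$ minus its mean. Then $\p_tW$ is $\phi*\mathfrak j$ minus its mean. Both means are $O(\tau\e^2)$, and $|W|\lesssim\e^2$. The remainder in the first order expansion of $[\LR D,W]$ depends only on $\p_x^2W\in S_2^0$, so
\[
i[\LR D,W]-(\p_xW)D\LR D^{-1}\in\Op S_2^{-1}.
\]
On the spectrum of $Y_\pm$, we have $\LR\xi^{-1}\le\La_1^{-1}$ and $\xi/\LR\xi=\pm1+O(\La_1^{-1})$. Using $\mathsf c=1+O(\e)$, $\|Y\|\lesssim\e$ and \eqref{S2}, we obtain
\[
\Big|\pm\frac d{dt}\int W|Y_\pm|^2-\int\phi*(\mathfrak e\pm\mathfrak j)\,|Y_\pm|^2\Big|\lea(\e+\La_1^{-1})\|\rho^{1/2}Y\|^2+\tau\e^4+\e^q.
\]
Put $X=\int_0^T\|\rho^{1/2}Y\|^2dt$. We integrate in time, add the two signs and use \eqref{coer}. This gives
\[
X\lea\e^4(1+\tau T)+T\e^q+(\e+\La_1^{-1})X.
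\]
We fix $n_1$ larger than the exponent of $\La_0$ implicit here. The last term is then absorbed, and $X\lea\e^{2+\theta}$.

Since $\cT$ is symmetric, \eqref{Yeq} and \eqref{S2} give
\[
\big|\|\ti Y(t)\|^2-\|\ti Y(0)\|^2\big|\lea X+T\e^q\lea\e^{2+\theta}.
\]
As $\|\ti Y\|\sim\|(y,\p_ty)\|_{\cH^0}$, the proof is complete.
\end{proof}

\section{The main estimate}\label{sec_main}

\begin{prop}\label{prop_main}
Let $s\ge s_0(K,\theta)$. There exists $C_1=C_1(K,\theta,s,F)\ge1$ such that, for small $\e$, \eqref{boot} implies
\[
\sup_{0\le t\le T}\|(u,\p_tu)(t)\|_{\cH^s}^2\le C_1\big(\|\varphi\|_{\cH^s}^2+\e^{2+\theta/32}\big).
\]
\end{prop}
\begin{proof}
We use Lemma \ref{lem_env} with $\ga=\theta/16$. Fix $j$, and put $m=\vartheta(\cdot-j)$ and
\[
a(\ze)=\tau^{-1}\big(m(\ze+\tau)-2m(\ze)+m(\ze-\tau)\big).
\]
Then $a$ is supported in $|\ze-j|\le2$ and $\sum|a|\lesssim1$. On $\tau\Z$ we have $m=\sum a(\ze)\mathsf k_\ze$, and hence $\sum m\nu_j=\sum aU$.

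Put $\ti U=\la(\ze^2/2-\ti H)$. It equals $U$ at the contact points, and in a gap it lies between $U$ and the chord of $U$. The function $U$ has Lipschitz constant $O(1)$ in $\ze$. A gap which contains a non-contact point has length at least $2\tau$, and hence $O(\la^{-1})$ by Lemma \ref{lem_env} (i). Therefore $|\ti U-U|\lesssim\la^{-1}$. On the other hand, Lemma \ref{lem_env} (ii), (iii) and \eqref{c2} give
\[
\max_{|\ze-j|\le2}|\p_t\ti U(t,\ze)|\lea\e^2\Theta^{\theta/16}(t)
\]
for almost every $t$. By Proposition \ref{prop_bil},
\[
\Big|\sum_\xi\vartheta(\xi-j)\big(\nu_j(t,\xi)-\nu_j(0,\xi)\big)\Big|\lea\la^{-1}+\e^{3\theta/4}\lesssim\e^{\theta/16}.
\]

Summing over $j$ and using \eqref{NFerr}, we get
\[
\|\om(D)z_\La(t)\|^2\lesssim\|\om(D)z_\La(0)\|^2+\e^{\theta/32}.
\]
After multiplication by $\e^2$, this is the desired bound for the frequencies $|\xi|\le\La_2$. Proposition \ref{prop_high} gives it for $|\xi|\ge\La_2$.
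\end{proof}

\section{Proofs of Theorems \ref{thm_R} and \ref{thm_T}}

We use the classical local theory of quasilinear hyperbolic equations; see \cite{Ka} and \cite[Chapter VI]{Ho2}. For $s\ge3$ and small data in $\cH^s$, on $\R$ or $\T_\ell$, there is a unique local solution which is continuous in $\cH^s$. It depends continuously on the data, is smooth if the data are smooth, and can be continued as long as its $\cH^s$ norm stays small. For small solutions the speed of propagation is at most $2$.

\begin{proof}[Proof of Theorem \ref{thm_T}]
By approximation and time reversal, it suffices to consider smooth data and $t\ge0$. We apply Proposition \ref{prop_main} with the parameters $K+1$, $\theta/2$ and $\e'=2C_1^{1/2}\e$. For small $\e$,
\[
\ell\le(\e')^{-K-1},\qquad\ell\e^{-2+\theta}\le\ell(\e')^{-2+\theta/2}.
\]
Let $T'\le\ell\e^{-2+\theta}$. If the $\cH^s$ norm of the solution is at most $\e'$ on $[0,T']$, then its square is at most
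\[
(\e')^2/4+C_1(\e')^{2+\theta/64}\le(\e')^2/2
\]
on this interval. A continuity argument gives existence up to the time $\ell\e^{-2+\theta}$, together with \eqref{bound}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_R}]
Let $T=\e^{-K}$ and $\ell=4T$. For $k\in\Z$, put
\[
\varphi_k(x)=\chi\Big(\frac{x-kT}{4T}\Big)\varphi(x),\qquad\e_k=\|\varphi_k\|_{\cH^s}.
\]
Then $\sum_k\e_k^2\lesssim\e^2$. The support of $\varphi_k$ has length at most $16T<2\pi\ell$, so we may regard $\varphi_k$ as a function on $\T_\ell$. If $\e_k=0$, put $u_k=0$. Otherwise $\ell\le\e_k^{-K-1}$ for small $\e$. Theorem \ref{thm_T}, with $K+1$ and $\theta=1/2$, then gives a periodic solution $u_k$ on $[-T,T]$ whose norm is $O(\e_k)$.

By the finite speed of propagation, the restrictions of the $u_k$ to the strips $|x-kT|\le T$ agree on the overlaps. They define a solution $u$ of \eqref{KG}--\eqref{data} on $[-T,T]\times\R$, and
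\[
\|(u,\p_tu)(t)\|_{\cH^s(\R)}^2\lesssim\sum_k\e_k^2\lesssim\e^2.
\]
Continuity in $t$ follows by dominated convergence in $k$, and uniqueness follows from the local theory.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Al} S. Alinhac, {\itshape The null condition for quasilinear wave equations in two space dimensions I}, Invent. Math. {\bfseries 145} (2001), 597--618.
\bibitem{Ba} D. Bambusi, {\itshape Birkhoff normal form for some nonlinear PDEs}, Comm. Math. Phys. {\bfseries 234} (2003), 253--285.
\bibitem{CC} L. Caffarelli and X. Cabr\'e, {\itshape Fully nonlinear elliptic equations}, Amer. Math. Soc., 1995.
\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, {\itshape Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$}, Comm. Pure Appl. Math. {\bfseries 57} (2004), 987--1014.
\bibitem{D97} J.-M. Delort, {\itshape Sur le temps d'existence pour l'\'equation de Klein--Gordon semi-lin\'eaire en dimension 1}, Bull. Soc. Math. France {\bfseries 125} (1997), 269--311.
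\bibitem{D01} J.-M. Delort, {\itshape Existence globale et comportement asymptotique pour l'\'equation de Klein--Gordon quasi lin\'eaire \`a donn\'ees petites en dimension 1}, Ann. Sci. \'Ecole Norm. Sup. {\bfseries 34} (2001), 1--61.
\bibitem{D12} J.-M. Delort, {\itshape A quasi-linear Birkhoff normal forms method. Application to the quasi-linear Klein--Gordon equation on $\mathbb S^1$}, Ast\'erisque {\bfseries 341} (2012).
\bibitem{GHZ} Y. Guo, L. Han and J. Zhang, {\itshape Absence of shocks for one dimensional Euler--Poisson system}, Arch. Ration. Mech. Anal. {\bfseries 223} (2017), 1057--1121.
\bibitem{Ho} L. H\"ormander, {\itshape The analysis of linear partial differential operators III}, Springer, 1985.
\bibitem{Ho2} L. H\"ormander, {\itshape Lectures on nonlinear hyperbolic differential equations}, Springer, 1997.
\bibitem{HIT} H. Huang, M. Ifrim and D. Tataru, {\itshape Enhanced lifespan bounds for 1D quasilinear Klein--Gordon flows}, preprint.
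\bibitem{IMT} M. Ifrim, R. Martinez and D. Tataru, {\itshape Global solutions for 1D cubic defocusing dispersive equations, Part V: low regularity NLS}, arXiv:2608.17156.
\bibitem{IT1} M. Ifrim and D. Tataru, {\itshape Global solutions for 1D cubic defocusing dispersive equations: Part I}, Forum Math. Pi {\bfseries 11} (2023).
\bibitem{IT2} M. Ifrim and D. Tataru, {\itshape Long time solutions for 1D cubic dispersive equations, Part II: the focusing case}, Vietnam J. Math. {\bfseries 52} (2024).
\bibitem{IT3} M. Ifrim and D. Tataru, {\itshape Global solutions for 1D cubic dispersive equations, Part III: the quasilinear Schr\"odinger flow}, Invent. Math. (2025).
\bibitem{IT4} M. Ifrim and D. Tataru, {\itshape Global solutions for 1D cubic defocusing dispersive equations, Part IV: general dispersion relations}, arXiv:2410.10052.
\bibitem{Ka} T. Kato, {\itshape The Cauchy problem for quasi-linear symmetric hyperbolic systems}, Arch. Rational Mech. Anal. {\bfseries 58} (1975), 181--205.
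\bibitem{KT1} T. K. Kato and K. Tsugawa, {\itshape Cancellation properties and unconditional well-posedness for the fifth order KdV type equations with periodic boundary condition}, Partial Differ. Equ. Appl. {\bfseries 5} (2024), Paper No. 18.
\bibitem{KT2} T. K. Kato and K. Tsugawa, {\itshape Cancellation properties and unconditional well-posedness for fifth order modified KdV type equations with periodic boundary conditions}, arXiv preprint, February 2025.
\bibitem{MTT} K. Moriyama, S. Tonegawa and Y. Tsutsumi, {\itshape Almost global existence of solutions for the quadratic semilinear Klein--Gordon equation in one space dimension}, Funkcial. Ekvac. {\bfseries 40} (1997), 313--333.
\bibitem{PV} F. Planchon and L. Vega, {\itshape Bilinear virial identities and applications}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bfseries 42} (2009), 261--290.
\bibitem{Sh} J. Shatah, {\itshape Normal forms and quadratic nonlinear Klein--Gordon equations}, Comm. Pure Appl. Math. {\bfseries 38} (1985), 685--696.
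\end{thebibliography}
\end{document}
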